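\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mkp}{\mathfrak{p}}
\newcommand{\mkg}{\mathfrak{g}}
\newcommand{\mkt}{\mathfrak{t}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Quantum marginals from low-lying excitations:\\ an exact algorithm in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The one-body quantum marginal problem asks whether given one-particle spectra come from a pure state. We solve it exactly and deterministically in time $2^{O(\sqrt r\log r)}$ times a polynomial in the bit length, where $r$ is the total number of one-particle modes. This holds for any number of distinguishable particles and for any number of fermions, although the dimension of the Hilbert space may be exponential in $r$. The spectra may be degenerate and may lie on the boundary of the spectral polytope. The algorithm rests on a structure theorem: the polytope is cut out by inequalities with integer coefficients of size $2^{O(\sqrt r\log r)}$. The theorem is sharp up to the logarithm, both for three distinguishable particles and for the generalised Pauli constraints at the Hartree--Fock vertex. For any number of particles of bounded local dimension, the problem is solvable in polynomial time.
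\end{abstract}

\section{Introduction}\label{sec:intro}

A pure state of many particles determines the reduced density matrices of the single particles. The one-body quantum marginal problem is the inverse question: given a list of spectra, is there a pure state whose reduced density matrices have these spectra? For fermions this is the pure one-body $N$-representability problem of quantum chemistry. For three distinguishable particles it is the question whether some multiple of a triple of partitions has a nonzero Kronecker coefficient \cite{Klyachko,CHM}.

The compatible spectra form a convex polytope, the \emph{spectral polytope} \cite{Kirwan,Ness}. It is known explicitly for some small fermionic systems \cite{BD,AK} and for any number of qubits \cite{HSS}. General descriptions of its inequalities were found in \cite{BS,Klyachko,AK,Ressayre,VW}, and recent programs compute such polytopes in small dimensions \cite{BDR,vdB}. Maci\k{a}\.zek and Tsanov \cite{MT} approached the polytope by counting excitations of a non-entangled ground state. They obtained an inner bound from doubly excited states and an outer bound from the local cone at the ground state, and they proposed the latter as a more accessible source of constraints.

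None of these descriptions decides efficiently whether a given point lies in the polytope. For three particles the decision problem is in $\mathsf{NP}\cap\mathsf{coNP}$ \cite{BCMW}. The proof uses the fact that the facets have integer coefficients of size $2^{O(r\log r)}$, where $r$ is the sum of the one-particle dimensions. The scaling algorithms of \cite{BFGOWW18,BFGOWW19} solve the problem to precision $\varepsilon$, using randomness, in time polynomial in $1/\varepsilon$ and in the dimension of the Hilbert space. With the known bounds, an exact answer requires an $\varepsilon$ that is exponentially small both in $r$ and in the bit length of the input. We refer to \cite{DSW} for a recent account. For the polytopes of individual entanglement classes, precision $2^{-\Omega(r)}$ is really necessary \cite{FR}.

In this paper we show that the spectral polytope of the whole Hilbert space behaves much better. Let $b$ be the bit length of the input. We prove the following.
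\begin{itemize}
\item[i)] For any system of distinguishable particles and any system of fermions, exact membership in the spectral polytope can be decided deterministically in time $2^{O(\sqrt r\log r)}\poly(b)$ (Theorem~\ref{thm:algorithm}). The dimension of the Hilbert space does not enter. The algorithm returns a violated inequality, or a state with the required spectra to any precision.
\item[ii)] In all these systems the polytope is cut out by inequalities with integer coefficients of size $2^{O(\sqrt r\log r)}$ (Theorem~\ref{thm:height}).
\item[iii)] Coefficients of size $2^{\Omega(\sqrt r)}$ are necessary. For fermions they occur already in the local cone at the ground state, on a face realised by doubly excited states (Theorems~\ref{thm:lowerD} and~\ref{thm:lowerF}).
\item[iv)] If all but two of the particles have bounded dimension, exact membership can be decided in deterministic polynomial time, whatever the number of particles (Theorem~\ref{thm:qudits}).
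\end{itemize}

The exponent $\sqrt r$ also comes from counting excitations. A constraint is given by a one-body Hamiltonian, and it is valid when the negative-energy part of every state can be removed by a local unitary. There are few local unitaries, so there are few configurations of negative energy. We deduce that the configurations which determine the constraint have at most \emph{two} excitations outside a core of $O(\sqrt r)$ low-lying energy levels. The core energies can be made almost integral by Dirichlet's theorem. Each remaining relation involves at most two unknown energies, and a single monotone rounding function preserves all such relations. To turn this into an algorithm, we minimise the distance of the momentum map from its target. Each step either reduces the distance by a fixed factor, however small it already is, or yields a Hamiltonian that can be rounded to a violated inequality.

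Several ingredients are borrowed. The tangent space criterion for a valid inequality is that of Ressayre \cite{Ressayre} and of Vergne and Walter \cite{VW}. Its relation to the second variation of the momentum map goes back to Kirwan \cite{KirwanBook} and Ness \cite{Ness}. Spectra are encoded by chains of matrices as in \cite{CBG}. Frank and Tardos \cite{FT} used simultaneous Diophantine approximation to shorten inequalities, and our descent direction is the Levenberg--Marquardt direction \cite{Marquardt}. The lower bounds use Klyachko's basic inequalities \cite{Klyachko}, whose faces were studied by Manivel \cite{Manivel}.

Sections~\ref{sec:prelim} and~\ref{sec:momentum} fix the notation and restate the problem in terms of one fibre of a momentum map. Section~\ref{sec:excitations} contains the counting and rounding arguments. The main results are proved in Section~\ref{sec:descent}. Section~\ref{sec:applications} treats qudits and the lower bounds.

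\section{Preliminaries}\label{sec:prelim}

We consider two scenarios, distinguishable particles and fermions:
\[
\text{(D)}\quad \mH=\CC^{n_1}\otimes\dots\otimes\CC^{n_L},
\qquad\qquad
\text{(F)}\quad \mH=\Lambda^N(\CC^{n_1}).
\]
In (D) we put $N_k=1$ for all $k$. In (F) we put $L=1$ and $N_1=N$, where $1\le N\le n_1$. A \emph{mode} is a basis vector of one of the spaces $\CC^{n_k}$. The number of modes is
\[
r=n_1+\dots+n_L,
\]
and we assume $r\ge2$. A \emph{configuration} $w$ is a set of modes with exactly $N_k$ elements in the $k$-th space for each $k$. Configurations label the standard orthonormal basis of $\mH$, which consists of product states in (D) and of Slater determinants in (F).

A Hermitian $n_k\times n_k$ matrix $X$ acts on $\mH$ as a one-body operator. The reduced density matrices of a vector $\Psi\in\mH$, not necessarily normalised, are defined by $\tr(\rho_k(\Psi)X)=\ip{\Psi}{X\Psi}$. Let $\eta^{(k)}(\Psi)$ be the spectrum of $\rho_k(\Psi)$ in non-increasing order.

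\begin{definition}[Spectral cone and its height]
The spectral cone $\mC\subset\RR^{1+r}$ is the set of all vectors
\[
q(\Psi)=\bigl(\|\Psi\|^2,\eta^{(1)}(\Psi),\dots,\eta^{(L)}(\Psi)\bigr),\qquad \Psi\in\mH.
\]
Its height is the least $Q$ such that $\mC$ is the solution set of a system of inequalities $a\cdot q\ge0$ with $a\in\ZZ^{1+r}$ and $\|a\|_\infty\le Q$.
\end{definition}

The spectral polytope is the section of $\mC$ on which the first coordinate equals one. Let $\mkt_+$ be the set of all $q=(z,\eta^{(1)},\dots,\eta^{(L)})$ such that each $\eta^{(k)}$ is non-increasing and has sum $N_kz$. It contains $\mC$, and it is cut out by integer inequalities with coefficients of absolute value at most $r$.

\section{Spectral cone via a fibre of the momentum map}\label{sec:momentum}

Eigenvalues are not smooth functions of the state. We therefore enlarge $\mH$ so that the marginal problem becomes a system of quadratic equations. Put
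\[
V=\mH\oplus\bigoplus_{k=1}^L\bigoplus_{j=1}^{n_k-1}\mathrm{Hom}(\CC^j,\CC^{j+1}),
\qquad
K=U(1)\times\prod_{k=1}^L\prod_{j=1}^{n_k}U(j),
\]
and write $v=(\Psi,(B_{k,j}))$ for a vector of $V$. Let $\mkp$ be the real vector space of tuples $X=(X_0,(X_{k,j}))$, where $X_0\in\RR$ and $X_{k,j}$ is a Hermitian $j\times j$ matrix. We give it the Hilbert--Schmidt product. The Lie algebra of $K$ is $i\mkp$, and we denote by $G$ and $\mkg$ the complexified group and algebra. The action on $V$ is
\[
\Psi\mapsto X_0\Psi+\sum_kX_{k,n_k}\Psi,
\qquad
B_{k,j}\mapsto X_{k,j+1}B_{k,j}-B_{k,j}X_{k,j}.
\]

The momentum map $\mu:V\to\mkp$ is defined by $\ip{\mu(v)}{X}=\ip{v}{Xv}$. It is $K$-equivariant. We have $\mu_0=\|\Psi\|^2$ and, omitting the index $k$ and putting $B_0=0$,
\[
\mu_j=B_{j-1}B_{j-1}^\dagger-B_j^\dagger B_j\quad(j<n),
\qquad
\mu_n=\rho(\Psi)+B_{n-1}B_{n-1}^\dagger .
\]
To $q=(z,\eta)\in\mkt_+$ we assign the tuple of scalar matrices $\chi=\chi(q)\in\mkp$ given by
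\[
\chi_0=z,\qquad \chi_j=\eta_{n-j+1}-\eta_{n-j}\quad(j<n),\qquad \chi_n=\eta_1 .
\]

\begin{lemma}\label{lem:arms}
A point $q\in\mkt_+$ lies in $\mC$ if and only if $\mu(v)=\chi(q)$ for some $v\in V$. Moreover, every $v=(\Psi,B)$ satisfies $\|q(\Psi)-q\|_\infty\le r\|\mu(v)-\chi(q)\|$.
\end{lemma}

\begin{proof}
The equations with $j<n$ read
\[
B_j^\dagger B_j=B_{j-1}B_{j-1}^\dagger+\eta_{n-j}-\eta_{n-j+1}.
\]
Their right-hand sides are positive semidefinite, so they can be solved one after another. The spectrum of $B_jB_j^\dagger$ is that of $B_j^\dagger B_j$ with one zero added. By induction it consists of the numbers $\eta_{n-j}-\eta_i$ with $n-j\le i\le n$. Hence $\eta_1-B_{n-1}B_{n-1}^\dagger$ has spectrum $\eta$. Multiplying $B_{n-1}$ on the left by a unitary, we can make this matrix equal to any Hermitian matrix with spectrum $\eta$. The equation with $j=n$ says that it equals $\rho(\Psi)$, which proves the first claim. If each equation holds up to an error $\varepsilon$, then each of the $n$ steps moves the eigenvalues by at most $\varepsilon$, by Weyl's inequality. This proves the second claim.
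\end{proof}

We record three elementary facts. First, all weights of $V$ have norm at most $r$, so
\begin{equation}\label{eq:norms}
\|Xv\|\le r\|X\|\|v\|,\qquad \|\mu(v)\|\le r\|v\|^2 .
\end{equation}
Second, the element $X^+$ with $X^+_0=1$ and $X^+_{k,j}=j$ acts on $V$ with eigenvalues at least one, so
\begin{equation}\label{eq:proper}
\|v\|^2\le\ip{\mu(v)}{X^+}.
\end{equation}
In particular $\mu$ is proper. Third, let $\kappa_k\in\mkp$ have $X_0=-N_k$, have $X_{k,j}=1$ for all $j$, and vanish elsewhere. It acts on $V$ as zero, and $\ip{\chi(q)}{\kappa_k}=\sum_i\eta^{(k)}_i-N_kz$. Thus
\begin{equation}\label{eq:kernel}
\ip{\mu(v)-\chi(q)}{\kappa_k}=0\qquad\text{for all }v\in V,\ q\in\mkt_+ .
\end{equation}

Let $h\in\mkp$ be diagonal. Apart from $h_0$ it has at most $r(r+1)/2<r^2$ diagonal entries $h_a$. These include one entry $h_i$ for each mode $i$. Every standard basis vector $w$ of $V$ is an eigenvector of $h$, and we call its eigenvalue $h(w)$ the \emph{energy} of $w$. A configuration has energy $h_0+\sum_{i\in w}h_i$. A matrix entry of $B_{k,j}$ has energy of the form $h_a-h_b$. We write $V(h\ge0)$ for the span of the basis vectors with $h(w)\ge0$, and similarly for other conditions.

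\begin{definition}[Admissible and critical elements]
A diagonal $h\in\mkp$ is admissible if $K\cdot V(h\ge0)=V$. Given $\tau>0$, it is $\tau$-critical if there is a vector $v'\in V(|h|<\tau)$ such that
\[
V(h>-\tau)+\mkg v'=V .
\]
\end{definition}

The next lemma is a version of the criterion of \cite{Ressayre,VW}.

\begin{lemma}\label{lem:admissible}
\emph{(i)} If $h$ is admissible, then
\[
\ip{h}{\chi(q)}\ge-\|h\|\,\|\mu(v)-\chi(q)\|\qquad\text{for all }v\in V,\ q\in\mkt_+ .
\]
In particular, the inequality $\ip{h}{\chi(q)}\ge0$ holds on $\mC$.

\emph{(ii)} If $h$ is $\tau$-critical, then $K\cdot V(h>-\tau)=V$.
\end{lemma}

\begin{proof}
(i) Choose $k\in K$ with $kv\in V(h\ge0)$. Then $\ip{h}{\mu(kv)}\ge0$. Since $\chi$ is central, $\|\mu(kv)-\chi\|=\|\mu(v)-\chi\|$, and the Cauchy--Schwarz inequality gives the claim.

(ii) The space $W=V(h>-\tau)$ is stable under a Borel subgroup of $G$. By the Iwasawa decomposition $GW=KW$, and this set is closed because $K$ is compact. The action map $G\times W\to V$ has a surjective differential at $(1,v')$. Its image therefore contains a nonempty Zariski open set, so it is dense. Hence $KW=V$.
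\end{proof}

\section{Excitations of the ground state and integer constraints}\label{sec:excitations}

In this section we replace a $\tau$-critical element by an admissible element with integer entries of controlled size.

\subsection{The core}

Let $h$ be $\tau$-critical. Number the modes of each one-particle space so that the entries $h_i$ are non-decreasing. Subtracting multiples of the $\kappa_k$ does not change any energy, so we may assume that $h_i=0$ for the $N_k$-th mode of the $k$-th space. The \emph{ground configuration} $w_0$ consists of the first $N_k$ modes of each space.

The \emph{excitations} of a configuration $w$ are the elements of $E(w)=w\setminus w_0$ in (D). In (F) they are the elements of the symmetric difference $E(w)=w\triangle w_0$. With $e_i=|h_i|$ we have in both cases
\begin{equation}\label{eq:energy}
h(w)=h(w_0)+\sum_{i\in E(w)}e_i .
\end{equation}
The modes that can be excitations fall into \emph{channels}. In (D), a channel consists of the modes of one particle that are not in $w_0$. The sets $E(w)$ are then the sets with at most one element in each channel. In (F) there are two channels, the holes $i\le N$ and the particles $i>N$. The sets $E(w)$ are those with equally many holes and particles. We identify $w$ with $E(w)$.

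Sort the modes of all channels by $e_i$, and cut the list wherever two consecutive values differ by at least $2\tau$. We call the pieces \emph{levels}. Values in one level differ by less than $2r\tau$, and values in different levels differ by at least $2\tau$.

A configuration $w$ is \emph{negative} if $h(w)\le-\tau$, and \emph{null} if $|h(w)|<\tau$. Write $w'\preceq w$ if there is an injection $\pi:E(w')\to E(w)$ with $e_i\le e_{\pi(i)}$ for all $i$. This relation is reflexive and transitive.

\begin{definition}[Minimal configurations and cores]
A configuration $w$ is minimal if it is not negative, but every $w'\preceq w$ with $h(w')<h(w)$ is negative. A core is a set of levels such that every minimal configuration has at most two excitations outside these levels.
\end{definition}

If $w$ is not negative, there is a minimal $w'\preceq w$. Indeed, take one of least energy among the $w'\preceq w$ that are not negative.

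\begin{lemma}\label{lem:core}
Every $\tau$-critical element has a core of at most $30\lceil4\sqrt r\rceil+15$ levels. In scenario \emph{(D)} with $L=3$, it also has a core of at most $\min_kn_k$ levels.
\end{lemma}

\begin{proof}
For the second claim, take the levels that meet the channel of the smallest particle.

For the first claim, put $m=\lceil4\sqrt r\rceil$ and $M=6m+3$. Go through the levels in increasing order. If fewer than $5M$ modes have been selected so far, and the current level contains a mode whose channel has fewer than $M$ selected modes, then select one such mode. We claim that the levels with a selected mode form a core.

If a mode $i$ lies outside these levels, then one of the following holds:
\begin{itemize}
\item[(a)] the channel of $i$ has $M$ selected modes, all in levels below that of $i$;
\item[(b)] there are $5M$ selected modes, all in levels below that of $i$.
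\end{itemize}
Case (b) cannot occur in (F), where there are only two channels.

Suppose that a minimal configuration $w$ has three such excitations $i_1,i_2,i_3$. In (D) put $\beta=\emptyset$. In (F) choose a set $\beta$ of at most three other excitations of $w$ such that $\beta\cup\{i_1,i_2,i_3\}$ has equally many holes and particles. We can find sets $J_1,J_2,J_3$ of $2m$ selected modes each, disjoint from one another and from $\beta$, such that
\begin{itemize}
\item all modes of $J_t$ lie in levels below that of $i_t$;
\item $\beta\cup\{j_1,j_2,j_3\}$ is a configuration whenever $j_t\in J_t$ for $t=1,2,3$.
\end{itemize}
In (F) we take $J_t$ in the channel of $i_t$, which is possible because $M=6m+3$. In (D) we first assign to each $i_t$ of type (a) its own channel. To each remaining $i_t$ we assign unused channels, one at a time, until they contain at least $M$ selected modes. Each index uses fewer than $2M$ selected modes, so $5M$ of them suffice. We then choose $J_t$ in the channels assigned to $i_t$.

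Split $J_t$ into its lower half $J_t^-$ and its upper half $J_t^+$. Let $S$ be the set of the $m^3$ configurations $\beta\cup\{j_1,j_2,j_3\}$ with $j_t\in J_t^+$. They are all negative, because $w$ is minimal.

We now use criticality. Let $\Psi'$ be the component of $v'$ in $\mH$. It is supported on null configurations. For distinct modes $i,j$ of one space, let $E_{ij}$ be the operator that moves a particle from $j$ to $i$. Diagonal operators preserve the support of $\Psi'$. Hence the projections of the vectors $E_{ij}\Psi'$ span the space of all negative configurations. It follows that
\begin{itemize}
\item there are at most $r^2$ negative configurations;
\item there are at least $m^3$ pairs $(i,j)$ such that moving a particle from $i$ to $j$ turns some configuration of $S$ into a null configuration.
\end{itemize}

In (D), the mode $i$ of such a pair lies in $J_1^+\cup J_2^+\cup J_3^+$ or in $w_0$. There are at most $3mr+r$ such pairs. This is less than $m^3$, since $m^2\ge16r$, and we have a contradiction.

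In (F), at most $12mr$ pairs involve a mode of $J=J_1\cup J_2\cup J_3$. So at least $m^3-12mr\ge4mr$ of our pairs avoid $J$. Each of them gives a null configuration $\beta'\cup\{j_1,j_2,j_3\}$ with $\beta'=\beta\triangle\{i,j\}$ and $j_t\in J_t^+$. Different pairs give different sets $\beta'$, because $\beta$ determines which of the two modes is occupied. Replacing every $j_t$ by an element of $J_t^-$ lowers the energy by at least $6\tau$, so the result is negative. This produces at least $4mr\cdot m^3>r^2$ different negative configurations, which is again a contradiction.
\end{proof}

\subsection{Rounding}

From now on $s$ denotes either bound of Lemma~\ref{lem:core}. Put
\begin{equation}\label{eq:constants}
T=32r^3,\qquad Q_0=120r\,T^{s+1},\qquad Q_1=17rQ_0,\qquad \tau=\frac1{2rTQ_0}.
\end{equation}
The numbers $Q_1$ and $1/\tau$ are of size $r^{O(s)}$.

\begin{lemma}\label{lem:rounding}
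Let $h$ be $\tau$-critical with $\|h\|\le2$. There are an admissible element $\tilde h$ with integer entries, an integer $Q\in[120r,Q_0]$ and a linear combination $\kappa$ of the $\kappa_k$ such that
\begin{itemize}
\item[\emph{(i)}] $\tilde h$ vanishes on $V(|h|<\tau)$;
\item[\emph{(ii)}] $\|\tilde h-2Q(h-\kappa)\|\le2r$ and $\|\tilde h\|\le Q_1$.
\end{itemize}
If $h$ is rational, then $\tilde h$ can be computed in time polynomial in $Q_0$ and the bit length of $h$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the shift made in the previous subsection, and write $h$ for $h-\kappa$. Then $|h_a|\le4$ for $a\ne0$, and $|h(w_0)|\le2r$.

Fix a core. Take one value $e_i$ from each of its levels, together with the number $h(w_0)$. Apply Dirichlet's approximation theorem to these at most $s+1$ numbers, multiplied by $120r$. We obtain a positive multiple $Q\le Q_0$ of $120r$ such that $\dist(Qx,\ZZ)\le1/T$ for each of the chosen numbers $x$. Since levels have width less than $2r\tau$,
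\begin{equation}\label{eq:dirichlet}
\dist(Qh(w_0),\ZZ)\le\frac1T,\qquad \dist(Qe_i,\ZZ)\le\frac2T\quad\text{for every mode $i$ in the core.}
\end{equation}

The numbers $\dist(Qh_a,\ZZ)$ with $a\neq0$ cut $[0,\frac12]$ into at most $r^2$ intervals. Let $\theta$ be the midpoint of a longest one, and put
\[
\varphi(x)=\lfloor x+\theta\rfloor+\lceil x-\theta\rceil,\qquad \gamma=\frac1{4r^2}.
\]
The function $\varphi$ is integer-valued, odd and non-decreasing. It satisfies $\varphi(x+1)=\varphi(x)+2$ and $|\varphi(x)-2x|<1$. Its jumps lie in $\pm\theta+\ZZ$. Therefore
\begin{equation}\label{eq:flat}
\varphi\text{ is constant on }(x-\gamma,x+\gamma)\text{ whenever }x\in\ZZ\text{ or }x\in\pm Qh_a+\ZZ,\ a\ne0 .
\end{equation}

Define $\tilde h_a=\varphi(Qh_a)$ for $a\ne0$, and choose the integer $\tilde h_0$ so that $\tilde h(w_0)=\varphi(Qh(w_0))$. Then $|\tilde h_a-2Qh_a|<1$ and $|\tilde h_0-2Qh_0|\le r+1$. Also $|\tilde h_a|\le9Q$ and $|\tilde h_0|\le14rQ$. This gives (ii). We claim that every basis vector $w$ of $V$ satisfies
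\begin{equation}\label{eq:signs}
h(w)>-\tau\ \Rightarrow\ \tilde h(w)\ge0,
\qquad\quad
|h(w)|<\tau\ \Rightarrow\ \tilde h(w)=0 .
\end{equation}

Note that $2Q\tau<\gamma$. For a basis vector of energy $h_a-h_b$, the claim follows at once from monotonicity and \eqref{eq:flat}. For configurations, the oddness of $\varphi$ turns \eqref{eq:energy} into
\[
\tilde h(w)=\varphi(Qh(w_0))+\sum_{i\in E(w)}\varphi(Qe_i).
\]

Suppose first that $w$ is minimal. Let $\xi_1,\xi_2$ be the values $Qe_i$ of its excitations outside the core, padded with zeros if there are fewer than two. Let $p$ be the sum of the integers nearest to $Qh(w_0)$ and to the values $Qe_i$ of its other excitations. By \eqref{eq:dirichlet},
\[
Qh(w)=p+\xi_1+\xi_2+\zeta,\qquad |\zeta|\le\frac{2r+1}{T},\qquad |\zeta|+Q\tau<\gamma .
\]
By \eqref{eq:flat},
\[
\tilde h(w)=2p+\varphi(\xi_1)+\varphi(\xi_2)=\varphi(p+\xi_1)-\varphi(-\xi_2).
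\]
The difference of the last two arguments is $Qh(w)-\zeta$. It is greater than $-\gamma$, and it is less than $\gamma$ if $w$ is null. So \eqref{eq:signs} follows from monotonicity and \eqref{eq:flat}.

Now let $w$ be any configuration that is not negative. Choose a minimal $w'\preceq w$, with injection $\pi$. Then $h(w)-h(w')$ is a sum of non-negative terms, of the form $e_{\pi(i)}-e_i$ or $e_j-0$. By monotonicity $\tilde h(w)\ge\tilde h(w')\ge0$. If $w$ is null, then $w'$ is null and each term is less than $2\tau$. Hence $\tilde h(w)=\tilde h(w')=0$ by \eqref{eq:flat}. This proves \eqref{eq:signs}.

Statement (i) is part of \eqref{eq:signs}. We also obtain $V(h>-\tau)\subset V(\tilde h\ge0)$, so $\tilde h$ is admissible by Lemma~\ref{lem:admissible}(ii). Finally, the core was constructed explicitly, and $Q$ can be found by trying all values.
\end{proof}

\section{Spectral cone from the descent of the momentum map}\label{sec:descent}

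Fix $q\in\mkt_+$ and put $\chi=\chi(q)$. For $v\in V$ define
\[
R=\mu(v)-\chi,\qquad f(v)=\|R\|^2 .
\]
Replacing $(v,q)$ by $(cv,c^2q)$ multiplies $R$ by $c^2$, so we may normalise $\|R\|$. After this normalisation $\|v\|$ may be enormous. It is essential that the estimates in the next two lemmas do not depend on $\|v\|$.

Let $D=D_v:V\to\mkp$ be the differential of $\mu$ at $v$. It is real-linear, and
\[
\mu(v+\delta)=\mu(v)+D\delta+\mu(\delta),\qquad
\ip{D\delta}{X}=2\,\mathrm{Re}\ip{Xv}{\delta},\qquad D^*X=2Xv .
\]
Put $Y=(1+DD^*)^{-1}R$, and define $\sigma\ge0$ by
\begin{equation}\label{eq:sigma}
\sigma^2=\ip{R}{R-Y}=\|R-Y\|^2+4\|Yv\|^2 .
\end{equation}
The second equality holds because $R-Y=DD^*Y$.

\begin{lemma}[Step along the orbit]\label{lem:flow}
If $\|R\|\le1$, then
\[
f\bigl(e^{-Y/(25r)}v\bigr)\le f(v)-\frac{\sigma^2}{50r}.
\]
\end{lemma}

\begin{proof}
We have $\|Y\|\le1$ and $\sigma\le1$. Put $X=2Y$, $v(t)=e^{-tX}v$ and $R(t)=\mu(v(t))-\chi$ for $0\le t\le t_0=1/(50r)$. For $A\in\mkp$, the second derivative of $\ip{v(t)}{Av(t)}$ is the expectation of
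\[
X^2A+2XAX+AX^2=[X,[X,A]]+4XAX .
\]
Both $\chi$ and $Y$ commute with $X$. Hence $Z(t)=R(t)-Y$ satisfies
\[
Z''=[X,[X,Z]]+4\mu(Xv(t)),\qquad Z(0)=R-Y,\qquad Z'(0)=-DD^*Y=-(R-Y).
\]

By \eqref{eq:norms} and \eqref{eq:sigma} we have $\|Xv(t)\|\le e^{2rt}\sigma$, so $\|4\mu(Xv(t))\|\le8r\sigma^2$. The operator $[X,\cdot\,]$ has norm at most $4$. Initially $\|Z\|$ and $\|Z'\|$ are at most $\sigma$. As long as both are at most $2\sigma$, we have $\|Z''\|\le32\sigma+8r\sigma^2\le24r\sigma$. Since $24rt_0<1$, both stay at most $2\sigma$ on $[0,t_0]$. In particular $\|R(t)\|\le2$. Therefore
\[
\frac{d^2}{dt^2}\|R(t)\|^2=2\|Z'\|^2+2\|[X,Z]\|^2+2\ip{R(t)}{4\mu(Xv(t))}\le(136+32r)\sigma^2\le100r\sigma^2 .
\]
The first derivative at $t=0$ equals $-2\sigma^2$. Taylor's formula at $t_0$ gives the claim.
\end{proof}

If $\sigma$ is small, then by \eqref{eq:sigma} the element $Y$ is close to $R$ and almost annihilates $v$. We diagonalise it and examine its negative eigenspaces.

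\begin{lemma}[Step off the orbit, or a constraint]\label{lem:escape}
Let $h\in\mkp$ be diagonal, with
\begin{equation}\label{eq:stuck}
\tfrac15\le\|h\|\le2,\qquad \|R-h\|\le\tau^2,\qquad \|hv\|\le\tau^2 .
\end{equation}

\emph{(i)} Suppose that $\delta\in V(h\le-\tau)$ satisfies $\|D\delta\|^2\le\tau\|\delta\|^2$ and $\frac{\tau}{16r^2}\le\|\delta\|^2\le\frac{\tau}{4r^2}$. Then for one of the two signs,
\[
f(v\pm\delta)\le f(v)-\frac{\tau^2}{64r^2}.
\]

\emph{(ii)} Suppose that $\|D\delta\|^2\ge\frac\tau4\|\delta\|^2$ for all $\delta\in V(h\le-\tau)$. Then $h$ is $\tau$-critical, and the element $\tilde h$ of Lemma~\ref{lem:rounding} satisfies $\ip{\tilde h}{\chi}<0$.
\end{lemma}

\begin{proof}
(i) By \eqref{eq:norms} we have $\ip{\delta}{R\delta}\le(-\tau+r\tau^2)\|\delta\|^2$. Hence
\begin{align*}
\tfrac12\bigl(f(v+\delta)+f(v-\delta)\bigr)-f(v)
&=2\ip{\delta}{R\delta}+\|D\delta\|^2+\|\mu(\delta)\|^2\\
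&\le-\tfrac\tau2\|\delta\|^2+r^2\|\delta\|^4\le-\tfrac\tau4\|\delta\|^2 .
\end{align*}

(ii) Let $v'$ be the orthogonal projection of $v$ to $V(|h|<\tau)$. Then $\|v-v'\|\le\|hv\|/\tau\le\tau$. Let $\delta$ be orthogonal to $V(h>-\tau)+\mkg v'$. Then $\delta\in V(h\le-\tau)$ and $D_{v'}\delta=0$. It follows that
\[
\tfrac12\sqrt\tau\,\|\delta\|\le\|D_v\delta\|=\|D_{v-v'}\delta\|\le2r\tau\|\delta\| .
\]
This forces $\delta=0$, so $h$ is $\tau$-critical.

By Lemma~\ref{lem:rounding}(i) we have $\tilde hv'=0$, so $\ip{v}{\tilde hv}\le rQ_1\tau^2\le1$. Further, $\ip{h}{R}\ge\frac1{30}$ and $\|R\|\le3$. Lemma~\ref{lem:rounding}(ii) and \eqref{eq:kernel} give
\[
\ip{\tilde h}{R}\ge2Q\ip{h}{R}-2r\|R\|\ge8r-6r=2r .
\]
Hence $\ip{\tilde h}{\chi}=\ip{v}{\tilde hv}-\ip{\tilde h}{R}<0$.
\end{proof}

We can now prove the main results. Recall that $s=O(\sqrt r)$ is allowed in all cases, so that $r^{O(s)}=2^{O(\sqrt r\log r)}$. All implied constants are absolute.

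\begin{theorem}\label{thm:height}
In scenarios \emph{(D)} and \emph{(F)}, the spectral cone has height at most $r^{O(s)}$. In particular, its height is at most $2^{O(\sqrt r\log r)}$. Moreover, if $q\in\mkt_+\setminus\mC$ has integer entries, then
\begin{equation}\label{eq:gap}
\|\mu(v)-\chi(q)\|\ge1/Q_1\qquad\text{for all }v\in V .
\end{equation}
\end{theorem}

\begin{proof}
Let $q\in\mkt_+\setminus\mC$ be a real point. Since $\mu$ is proper, $f$ attains its minimum at some $v$. The minimum is positive by Lemma~\ref{lem:arms}. Rescale so that $\|R\|=1$, and act by $K$ to make $R$ diagonal.

Lemma~\ref{lem:flow} gives $\sigma=0$. So $R=Y$ and $Rv=0$, and $h=R$ satisfies \eqref{eq:stuck}. No vector $\delta$ as in Lemma~\ref{lem:escape}(i) can exist at a minimum. Thus Lemma~\ref{lem:escape}(ii) applies. It gives an admissible integer element $\tilde h$ with $\|\tilde h\|\le Q_1$ and $\ip{\tilde h}{\chi(q)}<0$.

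The linear form $\ip{\tilde h}{\chi(\cdot)}$ has integer coefficients of absolute value at most $2rQ_1$, and it is non-negative on $\mC$ by Lemma~\ref{lem:admissible}(i). These forms and the inequalities of $\mkt_+$ therefore cut out $\mC$. If $q$ is integral, then $\ip{\tilde h}{\chi(q)}\le-1$, and Lemma~\ref{lem:admissible}(i) gives \eqref{eq:gap}.
\end{proof}

\begin{theorem}\label{thm:algorithm}
There is a deterministic algorithm which, given a system of type \emph{(D)} or \emph{(F)} and a rational point $q$ of bit length $b$, decides whether $q\in\mC$ in $r^{O(s)}\poly(b)$ bit operations. In particular, it runs in time
\[
2^{O(\sqrt r\log r)}\poly(b).
\]
If $q\notin\mC$, it returns an integer vector $a$ with $\|a\|_\infty\le r^{O(s)}$ which is non-negative on $\mC$ and satisfies $a\cdot q<0$. If $q\in\mC$ and $\varepsilon>0$ is given, it computes in time $r^{O(s)}\poly(b,\log\frac1\varepsilon)$ a vector $\Psi$ with $\|q(\Psi)-q\|_\infty\le\varepsilon$, written as a sum of product states or of Slater determinants.
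\end{theorem}

\begin{proof}
If $q\notin\mkt_+$, return a violated inequality of $\mkt_+$. Otherwise make $q$ integral by multiplying it by the square of a common denominator. Start from $v=0$ and repeat the following round.
\begin{enumerate}
\item Compute $R$. If $\|R\|<1/Q_1$, accept. Otherwise, for the duration of this round, rescale $(v,q)$ to $(cv,c^2q)$, where $c$ is a power of two such that $\frac14\le\|R\|\le1$.
\item Compute $Y$ and $\sigma^2$. If $\sigma\ge\tau^2/2$, replace $v$ by $e^{-Y/(25r)}v$ and end the round.
\item Otherwise act on $v$ by an element of $K$ that brings $Y$ to a diagonal form $h$. By \eqref{eq:sigma}, the conditions \eqref{eq:stuck} hold with a margin of at least $\tau^2/2$.
\item List the basis vectors of $V$ with $h(w)\le-\tau$, stopping if $\dim\mkp+1$ of them have been found. On their span, either find a vector $\delta$ as in Lemma~\ref{lem:escape}(i), or certify that $\|D\delta\|^2\ge\frac\tau4\|\delta\|^2$ throughout.
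\item In the first case, replace $v$ by whichever of $v\pm\delta$ has the smaller value of $f$. In the second case, reject and return the linear form $\ip{\tilde h}{\chi(\cdot)}$.
\end{enumerate}

\emph{Correctness.} Acceptance is correct by \eqref{eq:gap}. If the list in step 4 was cut short, then $D$ has a kernel on its span, so the first case occurs. Hence in the second case the list is complete, and Lemma~\ref{lem:escape}(ii) shows that the returned form separates $q$ from $\mC$.

\emph{Number of rounds.} By Lemmas~\ref{lem:flow} and~\ref{lem:escape}(i), every round that does not halt lowers the normalised value of $f$ by at least $\tau^4/(200r)$. We allow half of this amount for numerical errors. Each such round then multiplies $f$ by at most $1-\tau^4/(400r)$. Initially $f=\|\chi\|^2$, so the number of rounds is
\[
I=O\bigl(r\tau^{-4}\log(2+Q_1\|\chi\|)\bigr)=r^{O(s)}\poly(b).
\]

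\emph{Representation of the state.} We store the matrices $B_{k,j}$ explicitly. We store $\Psi$ as a linear combination of product states or Slater determinants, each given by a list of one-particle vectors. Steps 2 and 3 apply elements of $G$ and do not change the number of terms. Step 5 adds at most $\dim\mkp+1\le r^3+2$ terms. So there are $O(r^3I)$ terms at all times.

A one-body operator maps one term to a sum of at most $r+1$ terms. The inner product of two terms is a product of inner products in (D), and a determinant in (F). Hence $R$, the matrix of $DD^*$, and the value of $D$ on a basis vector can be computed exactly with $\poly(r,I)$ arithmetic operations.

The list in step 4 is also easy to produce. Every negative configuration is joined to $w_0$ by a sequence of one-particle moves that do not raise the energy. A breadth-first search from $w_0$ through negative configurations therefore finds them in polynomial time per item. The other basis vectors of $V$ are inspected directly.

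\emph{Precision.} By \eqref{eq:proper} and step 1, the normalised vector $v$ has norm at most $2^{\poly(r,b)}$ in every round. Thus there is $p=\poly(r,b)$, independent of the round, such that errors of size $2^{-p}$ in the group elements, in $h$ and in $\delta$ stay within the margins above. Matrix exponentials, and spectral decompositions of Hermitian matrices with backward error $2^{-p}$, can be computed in polynomial time, for instance by the Taylor series and by Jacobi's method. The same applies to the test in step 4, since its two thresholds differ by a factor of four.

We use dyadic approximations with $\poly(r,b)$ bits for the group elements, for $h$ and for $\delta$, and we update $v$ exactly. The bit lengths of the stored numbers then grow by $\poly(r,b)$ per round. The total cost is $\poly(r,b,I)$.

Finally, if $q\in\mC$, rejection never occurs. We may then ignore the stopping rule of step 1 and continue until $\|R\|\le\varepsilon/r$, with $b+\log\frac1\varepsilon$ in place of $b$ in the estimates. Lemma~\ref{lem:arms} gives the last claim.
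\end{proof}

\section{Applications and examples}\label{sec:applications}

\subsection{Distinguishable particles}

\paragraph{Many qudits.} For three particles, Lemma~\ref{lem:core} allows $s=\min_kn_k$. A system of many particles can be reduced to three-particle systems by writing its state as a matrix product state.

\begin{theorem}\label{thm:qudits}
In scenario \emph{(D)}, let $L\ge3$ and let $n$ be the third largest local dimension. Then exact membership in $\mC$ can be decided deterministically in time $r^{O(n)}\poly(b)$.
\end{theorem}

\begin{proof}
Put the two largest particles at positions $1$ and $L$. We first show that every point of $\mC$ is realised by a state whose Schmidt rank across each cut $\{1,\dots,k\}\,|\,\{k+1,\dots,L\}$ is at most $r^2$.

Let $\Psi=\sum_i\sqrt{p_i}\,\phi_i\otimes\phi_i'$ be the Schmidt decomposition across one cut. All one-particle reduced density matrices are linear in $(p_i)$, and together they lie in a real space of dimension at most $r^2$. By Carath\'eodory's theorem we may change the nonzero $p_i$ so that at most $r^2$ of them remain nonzero and the reduced density matrices are unchanged. The new state is obtained from $\Psi$ by an operator on either one side of the cut, whichever we choose. So no Schmidt rank across another cut increases, and we can treat the cuts one after another.

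Let $\mC_k$ be the spectral cone of $\CC^{r^2}\otimes\CC^{n_k}\otimes\CC^{r^2}$. We claim that $(z,\eta)\in\mC$ if and only if there are $\nu_2,\dots,\nu_{L-2}\in\RR^{r^2}$ with
\begin{equation}\label{eq:chain}
(z,\nu_{k-1},\eta^{(k)},\nu_k)\in\mC_k\qquad\text{for }2\le k\le L-1,
\end{equation}
where $\nu_1=\eta^{(1)}$ and $\nu_{L-1}=\eta^{(L)}$, padded with zeros.

For necessity, let $\nu_k$ be the Schmidt spectrum across the $k$-th cut. For sufficiency, start with a pure state of particle $1$ and an auxiliary system $\CC^{r^2}$, both with spectrum $\nu_1$. Suppose that particles $1,\dots,k-1$ have been built and that the auxiliary system has spectrum $\nu_{k-1}$. Take a state realising \eqref{eq:chain}. Its marginal on the last two factors has the same nonzero eigenvalues as $\nu_{k-1}$. Hence an isometry $\CC^{r^2}\to\CC^{n_k}\otimes\CC^{r^2}$ carries the state of the auxiliary system to this marginal. Applying it creates particle $k$ with spectrum $\eta^{(k)}$ and a new auxiliary system with spectrum $\nu_k$. The earlier marginals do not change. The last auxiliary system becomes particle $L$.

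By Theorems~\ref{thm:height} and~\ref{thm:algorithm} with $s\le n$, the system \eqref{eq:chain} defines a rational polyhedron whose inequalities have polynomial bit length, and it has a separation algorithm that takes time $r^{O(n)}$ times a polynomial in the length of its input. The ellipsoid method \cite[Section 6.4]{GLS} decides whether this polyhedron is empty, using polynomially many calls.
\end{proof}

\paragraph{Constraints of large height.} We next show that Theorem~\ref{thm:height} is nearly sharp. Suppose that an integer point $q\notin\mC$ lies within $\ell^1$-distance $\varepsilon$ of a point $q'\in\mC$. A valid integer inequality that is violated by $q$ satisfies $1\le a\cdot(q'-q)\le\varepsilon\|a\|_\infty$. So the height is at least $1/\varepsilon$.

We construct such points from mixed states of two particles. Let $m\ge2$. Take vertices $a_0,\dots,a_m$ and $b_0,\dots,b_m$, with the distinct potentials
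\[
y(a_0)=0,\qquad y(a_k)=2^k\quad(k\ge1),\qquad y(b_k)=y(a_k)+\tfrac12 .
\]
Let $\Gamma$ be either the complete bipartite graph between the $a_k$ and the $b_k$, or the complete graph on all vertices. Its edges label a basis of $\mH_\Gamma=\CC^{m+1}\otimes\CC^{m+1}$ or of $\mH_\Gamma=\Lambda^2(\CC^{2m+2})$, respectively. The potential of an edge is the sum of the potentials of its ends. Let $y_1\ge\dots\ge y_p$ be the potentials of all edges.

Let $\eta$ be a real function on the vertices, and let $\nu\in\RR^p$ be non-increasing. We call $(\eta,\nu)$ \emph{compatible} if some positive semidefinite operator on $\mH_\Gamma$ has spectrum $\nu$ and has diagonal one-particle marginals with entries $\eta$. By von Neumann's trace inequality, a compatible pair satisfies the basic inequality \cite{Klyachko}
\begin{equation}\label{eq:basic}
\sum_iy(i)\eta_i\le\sum_{j=1}^py_j\nu_j .
\end{equation}

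\begin{lemma}\label{lem:close}
There are an incompatible pair $(\eta,\nu)$ with positive integer entries and a compatible pair $(\eta',\nu)$ such that $\|\eta-\eta'\|_1=2^{2-m}$. In each one-particle space, $\eta$ and $\eta'$ increase with the potential and have the same sum.
\end{lemma}

\begin{proof}
Group the edges into classes of equal potential. Two edges of one class have no common vertex, so each class is root-distinct in the sense of \cite{Wildberger,MT}. Consequently, an operator that is block diagonal with respect to the classes has diagonal marginals. If $x$ is its diagonal, these marginals are $\partial x$, where $(\partial x)_i$ is the sum of $x$ over the edges at $i$.

Distribute the entries of $\nu^\circ=p!\,(p,p-1,\dots,1)$ over the edges in order of decreasing potential. Let $x^\circ$ be obtained by averaging over each class, and put $\eta^\circ=\partial x^\circ$. Then $x^\circ$ is integral and strictly increasing in the potential. Hence so is $\eta^\circ$ in each one-particle space. The pair $(\eta^\circ,\nu^\circ)$ satisfies \eqref{eq:basic} with equality.

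Write $[\cdot]$ for the indicator of a vertex or an edge, and put $d_k=[a_k]-[a_0]$. For $1\le k<m$, the vector
\[
g_k=[a_{k+1}b_0]-[a_kb_k]+[a_0b_k]-[a_kb_0]
\]
has sum zero on every class, and $\partial g_k=d_{k+1}-2d_k$. Therefore $\xi=-\sum_{k=1}^{m-1}2^{-k}g_k$ satisfies $\partial\xi=d_1-2^{1-m}d_m$.

Let $c$ be a large integer, and put $\nu=c\nu^\circ$. The entries of $\nu^\circ$ are distinct. So on each class, $cx^\circ+\xi$ is majorised by the corresponding part of $\nu$. By the Schur--Horn theorem \cite{Horn} it is the diagonal of a block diagonal operator with spectrum $\nu$. Hence $\eta'=c\eta^\circ+d_1-2^{1-m}d_m$ is compatible with $\nu$. The integer vector $\eta=c\eta^\circ+d_1$ violates \eqref{eq:basic}, because $y(a_1)>y(a_0)$. For large $c$ both vectors are positive and ordered like $\eta^\circ$.
\end{proof}

\begin{theorem}\label{thm:lowerD}
For $n\ge9$, the spectral cone of $\CC^n\otimes\CC^n\otimes\CC^n$ has height at least $2^{\lfloor\sqrt n\rfloor-3}$.
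\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:close} to the bipartite graph with $m+1=\lfloor\sqrt n\rfloor$, so that $p\le n$. Use $\nu$ as the spectrum of the third particle, put $z=\sum_j\nu_j$, and pad all spectra with zeros. By purification, the resulting point lies in $\mC$ exactly when the pair is compatible. We obtain an integer point outside $\mC$ within distance $2^{2-m}$ of $\mC$.
\end{proof}

\subsection{Fermions}

Let $\lambda=(1,\dots,1,0,\dots,0)$ be the Hartree--Fock vertex, and let $\Psi_0$ be the Slater determinant of the first $N$ modes. Let $\mH_{\ge2}$ be the span of the configurations with at least two holes among these modes. The \emph{local cone} $\mC_\lambda$ is the set of $(z,\eta)\in\mkt_+$ for which there is $\Phi\in\mH_{\ge2}$ such that the hole block and the particle block of $\rho(\Phi)$ are diagonal and
\begin{equation}\label{eq:local}
\eta-z\lambda=\mathrm{diag}\,\rho(\Phi)-\|\Phi\|^2\lambda .
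\end{equation}
By a theorem of Sjamaar \cite{Sjamaar}, in the form given in \cite[Sections 3 and 4]{MT}, this is a rational polyhedral cone that contains $\mC$. It is the outer bound of \cite{MT}. We define its height in the same way as for $\mC$.

\begin{theorem}\label{thm:lowerF}
Let $m\ge2$, $N=2m^2+3m+2$ and $r=N+2m+2$. For $\Lambda^N(\CC^r)$, both $\mC$ and $\mC_\lambda$ have height at least $2^{m-2}=2^{\Omega(\sqrt r)}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:close} to the complete graph, which has $p=N-1$ edges. Identify its vertices with the last $2m+2$ modes, in order of decreasing potential. Put $u=\sum_j\nu_j$ and $z=3u$. Define the point
\[
q=(z;\ z-\nu_p,\dots,z-\nu_1,\ z-u,\ \eta)\in\mkt_+,
\]
and define $q'$ in the same way from $\eta'$. It suffices to show that $q'\in\mC$ and $q\notin\mC_\lambda$.

The doubly excited configurations in which mode $N$ is empty span a space
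\[
\mathcal{D}\cong\CC^{N-1}\otimes\Lambda^2(\CC^{2m+2}),
\]
where the first factor records the other hole. Since $(\eta',\nu)$ is compatible, it has a purification $\Phi'\in\mathcal D$ whose first marginal is $\mathrm{diag}(\nu_p,\dots,\nu_1)$. The matrix $\rho(\Phi')$ is diagonal, and no one-body operator connects $\Phi'$ with $\Psi_0$. Hence $\sqrt{z-u}\,\Psi_0+\Phi'$ realises $q'$.

Suppose that some $\Phi\in\mH_{\ge2}$ witnesses $q\in\mC_\lambda$. By \eqref{eq:local}, the operator
\[
(\text{number of holes in modes }1,\dots,N-1)-(\text{number of holes in mode }N)
\]
has expectation $\sum_j\nu_j-u=0$ in $\Phi$. On $\mH_{\ge2}$ this operator is non-negative, with kernel $\mathcal D$. So $\Phi\in\mathcal D$. The first marginal of $\Phi$ has spectrum $\nu$. Its second marginal is then an operator on $\Lambda^2(\CC^{2m+2})$ with spectrum $\nu$ and one-particle marginal $\mathrm{diag}(\eta)$. This contradicts the incompatibility of $(\eta,\nu)$.
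\end{proof}

\section{Summary and outlook}

We have shown that the one-body quantum marginal problem, for distinguishable particles and for fermions, can be solved exactly and deterministically in time subexponential in the number of modes and polynomial in the bit length. The reason is that the configurations which determine a constraint have at most two excitations outside $O(\sqrt r)$ energy levels. This also fixes the size of the constraints: in the worst case, the logarithm of the height lies between $\Omega(\sqrt r)$ and $O(\sqrt r\log r)$. The lower bound is attained at the Hartree--Fock vertex. In this respect, the local cone at the ground state is as complicated as the whole polytope.

We do not obtain a polynomial-time algorithm in general. The running time of our method is polynomial in the bound on the height, and Theorems~\ref{thm:lowerD} and~\ref{thm:lowerF} show that a better bound could remove at most the logarithm from the exponent. In the examples behind these theorems, the large coefficients come from an ordinary system of linear equations. It would therefore be natural to combine the descent of Section~\ref{sec:descent} with the rescaling methods of linear programming. The fermionic Fock space is not covered either, because Lemma~\ref{lem:arms} is specific to unitary groups.

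\begin{thebibliography}{99}

\bibitem{MT} Maci\k{a}\.zek, T., Tsanov, V., \emph{Quantum marginals from pure doubly excited states}, J. Phys. A 50, 465304 (2017), arXiv:1705.05445.

\bibitem{Klyachko} Klyachko, A., \emph{Quantum marginal problem and representations of the symmetric group}, arXiv:quant-ph/0409113 (2004).

\bibitem{CHM} Christandl, M., Harrow, A. W., Mitchison, G., \emph{Nonzero Kronecker coefficients and what they tell us about spectra}, Commun. Math. Phys. 270, 575--585 (2007).

\bibitem{Kirwan} Kirwan, F., \emph{Convexity properties of the moment mapping, III}, Invent. Math. 77, 547--552 (1984).

\bibitem{KirwanBook} Kirwan, F., \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}, Princeton University Press (1984).

\bibitem{Ness} Ness, L., \emph{A stratification of the null cone via the moment map}, with an appendix by D. Mumford, Amer. J. Math. 106, 1281--1329 (1984).

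\bibitem{BD} Borland, R. E., Dennis, K., \emph{The conditions on the one-matrix for three-body fermion wavefunctions with one-rank equal to six}, J. Phys. B 5, 7--15 (1972).

\bibitem{AK} Altunbulak, M., Klyachko, A., \emph{The Pauli principle revisited}, Commun. Math. Phys. 282, 287--322 (2008).

\bibitem{HSS} Higuchi, A., Sudbery, A., Szulc, J., \emph{One-qubit reduced states of a pure many-qubit state: polygon inequalities}, Phys. Rev. Lett. 90, 107902 (2003).

\bibitem{BS} Berenstein, A., Sjamaar, R., \emph{Coadjoint orbits, moment polytopes, and the Hilbert--Mumford criterion}, J. Amer. Math. Soc. 13, 433--466 (2000).

\bibitem{Ressayre} Ressayre, N., \emph{Geometric invariant theory and the generalized eigenvalue problem}, Invent. Math. 180, 389--441 (2010).

\bibitem{VW} Vergne, M., Walter, M., \emph{Inequalities for moment cones of finite-dimensional representations}, J. Symplectic Geom. 15, 1209--1250 (2017), arXiv:1410.8144.

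\bibitem{BDR} Bulois, M., Denis, R., Ressayre, N., \emph{An algorithm to compute the Kronecker cone and other moment cones}, arXiv:2505.08812 (2025).

\bibitem{vdB} van den Berg, M., Christandl, M., Lysikov, V., Nieuwboer, H., Walter, M., Zuiddam, J., \emph{Computing moment polytopes --- with a focus on tensors, entanglement and matrix multiplication}, arXiv:2510.08336 (2025).

\bibitem{BCMW} B\"urgisser, P., Christandl, M., Mulmuley, K. D., Walter, M., \emph{Membership in moment polytopes is in NP and coNP}, SIAM J. Comput. 46, 972--991 (2017).

\bibitem{BFGOWW18} B\"urgisser, P., Franks, C., Garg, A., Oliveira, R., Walter, M., Wigderson, A., \emph{Efficient algorithms for tensor scaling, quantum marginals and moment polytopes}, Proc. FOCS 2018, arXiv:1804.04739.

\bibitem{BFGOWW19} B\"urgisser, P., Franks, C., Garg, A., Oliveira, R., Walter, M., Wigderson, A., \emph{Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes}, Proc. FOCS 2019.

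\bibitem{DSW} Do\u{g}an, M. L., Sakabe, K., Walter, M., \emph{Convex optimization on moment polytopes: Hadamard mirror descent and efficient algorithms for quantum functionals and other tensor parameters}, arXiv:2609.06633 (2026).

\bibitem{FR} Franks, C., Reichenbach, P., \emph{Barriers for recent methods in geodesic optimization}, Proc. CCC 2021.

\bibitem{CBG} Crawley-Boevey, W., Geiss, C., \emph{Horn's problem and semi-stability for quiver representations}, in: Representations of Algebras, Vol. I, Beijing Normal University Press, 40--48 (2002).

\bibitem{FT} Frank, A., Tardos, \'E., \emph{An application of simultaneous Diophantine approximation in combinatorial optimization}, Combinatorica 7, 49--65 (1987).

\bibitem{Marquardt} Marquardt, D. W., \emph{An algorithm for least-squares estimation of nonlinear parameters}, J. Soc. Indust. Appl. Math. 11, 431--441 (1963).

\bibitem{Manivel} Manivel, L., \emph{On the asymptotics of Kronecker coefficients}, J. Algebraic Combin. 42, 999--1025 (2015), arXiv:1411.3498.

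\bibitem{GLS} Gr\"otschel, M., Lov\'asz, L., Schrijver, A., \emph{Geometric Algorithms and Combinatorial Optimization}, Springer (1988).

\bibitem{Wildberger} Wildberger, N. J., \emph{The moment map of a Lie group representation}, Trans. Amer. Math. Soc. 330, 257--268 (1992).

\bibitem{Horn} Horn, A., \emph{Doubly stochastic matrices and the diagonal of a rotation matrix}, Amer. J. Math. 76, 620--630 (1954).

\bibitem{Sjamaar} Sjamaar, R., \emph{Convexity properties of the moment mapping re-examined}, Adv. Math. 138, 46--91 (1998).

\end{thebibliography}
\end{document}
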